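\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Nm}{\mathrm{N}}
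\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}

\title[Torsion in class groups of Galois number fields]{An unconditional power saving for torsion in class groups of Galois number fields of growing degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $\ell$-torsion in the class group of a Galois number field of discriminant $D$ has order at most $D^{1/2-1/(17\ell^2)}$, as soon as the degree and the root discriminant exceed a constant depending only on $\ell$. The bound is unconditional, and neither its exponent nor its constant depends on the degree or on the Galois group. It applies to abelian fields of large degree, to division fields of elliptic curves and to Hilbert class fields of imaginary quadratic fields. The main tool is an analogue for ideal lattices of Castelnuovo's genus bound, made uniform in the degree by the reverse Minkowski theorem.
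\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\ell\geq 2$ be an integer. Let $K$ be a number field of degree $n\geq 2$, with class group $\Cl_K$, absolute discriminant $D$ and root discriminant $\rho=D^{1/n}$. This paper bounds the torsion subgroup $\Cl_K[\ell]$ when $K$ is Galois over $\bQ$ and $n$ is allowed to grow.

The class number formula gives the trivial bound
\begin{equation}\label{eq:trivial}
   |\Cl_K[\ell]|\leq|\Cl_K|\leq 12\,(e\log\rho)^nD^{1/2}
\end{equation}
(see \S\ref{sec:main}). The right hand side is $D^{1/2+o(1)}$ as $\rho\to\infty$. Much more is expected \cite{BS,Du,Zh}.

\begin{conj}\label{conj}
For every $\epsilon>0$ one has $|\Cl_K[\ell]|\ll_{n,\ell,\epsilon}D^\epsilon$.
\end{conj}

The first problem is to save any fixed power of $D$ in \eqref{eq:trivial}. The standard result is that of Ellenberg and Venkatesh \cite{EV}, who showed under the generalized Riemann hypothesis (GRH) that
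\begin{equation}\label{eq:EV}
   |\Cl_K[\ell]|\ll_{n,\ell,\epsilon}D^{\frac12-\frac{1}{2\ell(n-1)}+\epsilon}.
\end{equation}
The factor saved here is about $\rho^{1/(2\ell)}$, while the trivial bound is about $\rho^{n/2}$. In a family of growing degree, such as the division fields of an elliptic curve, \eqref{eq:EV} therefore gives no power saving, even under GRH and even if the implied constant is ignored.

Theorem~\ref{thm:main} solves the power saving problem for Galois fields whose degree and root discriminant are both large. It provides an absolute constant $C$ such that, for every Galois number field $K\neq\bQ$ and every $\ell\geq2$,
\begin{equation}\label{eq:main}
   |\Cl_K[\ell]|\leq D^{\frac12-\frac1{16\ell^2}+C\left(\frac1{\log n}+\frac{\log\log 3\rho}{\log\rho}\right)}.
\end{equation}
In particular, $|\Cl_K[\ell]|\leq D^{1/2-1/(17\ell^2)}$ once $n$ and $\rho$ are large in terms of $\ell$. No relation between $n$ and $\rho$ is required, and no unproved hypothesis is used. We do not prove Conjecture~\ref{conj}, and \eqref{eq:main} says nothing new when $n$ or $\rho$ is small.

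The published bounds for $\Cl_K[\ell]$ that we know of are mainly concerned with fixed degree. For $\ell=2$, the saving $D^{1/(2n)}$ holds unconditionally \cite{BST}. For arbitrary $K$ and $\ell$, Lemke Oliver and Zaman \cite{LZ} improve the trivial bound, but not by a power of $D$. Kl\"uners and Wang \cite{KW} prove Conjecture~\ref{conj} when the Galois group is an $\ell$-group. Wang \cite{Wa} obtains a power saving for the Galois groups $(\bZ/p\bZ)^r$ with $r\geq2$; her exponent does not decay with $r$, though it does with $p$. Heath-Brown \cite{HB} and Frei, Sofos and Widmer \cite{FSW} work with hypotheses weaker than GRH. In growing degree, Amoroso and Dvornicich \cite{AD} use small primes and heights to bound the exponent of the class group of a CM field from below.

As in \cite{EV}, we show that the $\ell$-th powers of small prime ideals are spread over many classes. In \cite{EV} the primes are taken so small that no two of these powers collide. Ellenberg \cite{El} proposed to allow collisions and to count them (see also \cite{Wi}). We allow them too, and we bound one fiber at a time. A fiber consists of short vectors in a single ideal lattice, that is, of sections of an arithmetic line bundle. On a curve, Castelnuovo's genus bound says that a birational line bundle whose degree is a small fraction of the genus has very few sections. We prove an analogue for number fields.

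In \S\ref{sec:lattices}, we attach to a Euclidean lattice its largest sublattice of minimal covolume, and we show that this sublattice is nonzero when there are many short vectors. In \S\ref{sec:cast}, we combine this with the linear version of Kneser's theorem to prove the Castelnuovo inequality (Theorem~\ref{thm:cast}). It lets us use primes of norm about $D^{1/(8\ell^2)}$, whatever the degree. In \S\ref{sec:primes}, we show that a Galois field of large degree has many primes of this size. Following Weiss \cite{We}, we apply Linnik's theorem over the fixed field of a large abelian subgroup. In \S\ref{sec:proof}, we deduce the bound for $\Cl_K[\ell]$.

\vspace{1em}
\noindent{\bf Notation.}
The symbols $K,n,D,\rho,\ell$ keep the above meaning, but $K$ is assumed Galois only where this is stated. By Minkowski's bound, $\rho\geq\sqrt3$. We denote by $R$ the regulator of $K$, by $w$ the number of its roots of unity, by $\Nm$ the absolute norm, and by $\ell\,\Cl_K$ the subgroup of $\ell$-th powers in $\Cl_K$. For $x\in K_\bR=K\otimes_\bQ\bR$, put
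\[
   \|x\|=\Big(\sum_{\sigma}|\sigma(x)|^2\Big)^{1/2},\qquad \|x\|_\infty=\max_\sigma|\sigma(x)|,
\]
where $\sigma$ runs over the $n$ embeddings $K\hookrightarrow\bC$. Then $\|x\|\leq\sqrt n\,\|x\|_\infty$ and $\|xy\|\leq\|x\|_\infty\|y\|$. A fractional ideal $\fa$ has covolume $\Nm\fa\cdot D^{1/2}$ for $\|\cdot\|$.

We write $M(X)$ for the number of prime ideals of $K$ of norm at most $X$ whose ramification index and residue degree over $\bQ$ are both $1$. From now on, the constants $c_0,c_1,\dots$ and all implied constants are absolute.

\section{Dense sublattices of Euclidean lattices}\label{sec:lattices}

This section contains the geometry of numbers that we need. The construction in \S\ref{sec:flat} is one step of the canonical filtration of Stuhler \cite{St} and Grayson \cite{Gra}.

\subsection{Some notation}

A \emph{lattice} is a free $\bZ$-module $\Lambda$ of finite rank with a Euclidean norm on $\Lambda_\bR$. A \emph{sublattice} is any subgroup, of any rank, with the induced norm. The zero lattice has covolume $1$. A sublattice $N$ is \emph{saturated} if $\Lambda/N$ is torsion free. In that case $\Lambda/N$ is a lattice for the quotient norm, and
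\begin{equation}\label{eq:mult}
   \covol(\Lambda)=\covol(N)\covol(\Lambda/N).
\end{equation}
Only finitely many sublattices have covolume below a given bound. Indeed, a saturated sublattice of rank $j$ is determined by a vector of $\bigwedge^j\Lambda$ whose length is its covolume, and it has finitely many subgroups of each finite index.

\subsection{The sublattice $\Lambda^\flat$}\label{sec:flat}

Call a sublattice of $\Lambda$ \emph{minimizing} if its covolume is the least among all sublattices. A minimizing sublattice is saturated and has covolume at most $1$. Call a homomorphism of lattices a \emph{contraction} if its $\bR$-linear extension does not increase norms.

\begin{lemma}\label{lem:funct}
Let $f:\Lambda\to\Lambda'$ be a contraction. Let $N\subset\Lambda$ be minimizing, and let $N'\subset\Lambda'$ be minimizing of the largest possible rank. Then $f(N)\subset N'$.
\end{lemma}

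\begin{proof}
Put $N_0=N\cap f^{-1}(N')$. It is saturated in $N$, because $N'$ is saturated in $\Lambda'$. Since $N$ is minimizing, \eqref{eq:mult} gives $\covol(N/N_0)\leq1$. The map $f$ induces a bijective contraction $N/N_0\to(f(N)+N')/N'$, so the target also has covolume at most $1$. By \eqref{eq:mult} again,
\[
   \covol(f(N)+N')\leq\covol(N').
\]
Thus $f(N)+N'$ is minimizing, and it has the same rank as $N'$. As $N'$ is saturated, $f(N)+N'=N'$.
\end{proof}

Taking $f$ to be the identity, we see that one minimizing sublattice contains all the others.

\begin{defn}
We denote by $\Lambda^\flat$ the largest minimizing sublattice of $\Lambda$.
\end{defn}

Lemma~\ref{lem:funct} says that $f(\Lambda^\flat)\subset(\Lambda')^\flat$ for every contraction $f$. If $\covol(\Lambda)>1$, then $\Lambda^\flat$ has smaller rank than $\Lambda$.

\subsection{The reverse Minkowski theorem}

A lattice is \emph{stable} if it has covolume $1$ and all its sublattices have covolume at least $1$. Its \emph{covering radius} is the largest distance from a point of $\Lambda_\bR$ to $\Lambda$.

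\begin{thm}[\cite{RS,KL}]\label{thm:RS}
A stable lattice of rank $n$ has covering radius at most $c_0\sqrt n$.
\end{thm}

Regev and Stephens-Davidowitz \cite[\S6]{RS} prove the bound $O(L_n\sqrt n)$, where $L_n$ is the largest isotropic constant of a symmetric convex body of dimension at most $n$. Klartag and Lehec \cite{KL} prove that $L_n$ is bounded.

\begin{prop}\label{prop:dense}
If a lattice $\Lambda$ of rank $n$ has more than $c_1^n$ vectors of length at most $\sqrt n$, then $\Lambda^\flat\neq0$.
\end{prop}

\begin{proof}
Suppose that $\Lambda^\flat=0$. Then all sublattices have covolume at least $1$. We must bound the number of vectors of length at most $\sqrt n$.

Let $q_0$ be the square of the norm. Consider the quadratic forms $q$ with $0\leq q\leq q_0$ for which every sublattice has Gram determinant at least $1$. They are positive definite and form a nonempty compact set. Replace $q_0$ by a form in this set for which $\covol(\Lambda)$ is least. This can only increase the number of short vectors.

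We claim that $\Lambda$ is now stable. Let $N$ be its largest minimizing sublattice for the new norm, so that $\covol(N)=1$. There is $\eta>0$ such that every sublattice not contained in $N$ has covolume at least $1+\eta$. Suppose that $N\neq\Lambda$, and multiply the norm on the orthogonal complement of $N_\bR$ by $t=(1+\eta)^{-1/n}$. Sublattices of $N$ are unaffected, and all other covolumes are multiplied by at least $t^n$. So the resulting form is still in our set, and it has smaller $\covol(\Lambda)$. This contradiction proves the claim.

The Voronoi cells of the vectors of length at most $\sqrt n$ have volume $1$ and disjoint interiors. By Theorem~\ref{thm:RS}, they lie in the ball of radius $(1+c_0)\sqrt n$. The volume of this ball is at most $c_1^n$ with $c_1=(1+c_0)\sqrt{2\pi e}$.
\end{proof}

\section{A Castelnuovo inequality for ideal lattices}\label{sec:cast}

For a nonzero integral ideal $\fa$ of $K$ and a real number $b\geq1$, put
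\[
   S(\fa,b)=\{x\in\fa^{-1}:\|x\|_\infty\leq b\},\qquad Y(\fa,b)=b^n\,\Nm\fa .
\]
In the analogy with curves, $\log|S(\fa,b)|$, $\log Y(\fa,b)$ and $\frac12\log D$ correspond to the dimension of the space of sections, the degree and the genus. An analogue of Clifford's theorem in this setting is due to Groenewegen \cite{Gro}. Linear versions of addition theorems were applied to the successive minima of orders by Vemulapalli \cite{Ve}.

\subsection{Statement of the inequality}

\begin{thm}\label{thm:cast}
Put $S=S(\fa,b)$ and $Y=Y(\fa,b)$. Suppose that $S$ generates the field $K$, and let $k\geq2$ be an integer with $Y^k<D^{1/2}$. Then
\[
   |S|\leq c_2^n\,Y^{2/k}.
\]
\end{thm}

\begin{rmk}
The exponent has the right order in $k$. Fix $n>4k$, let $a$ be a large prime, and take $K=\bQ(\theta)$ with $\theta^n=a$, $\fa=\cO_K$ and $b=a^{1/(4k)}$. The hypotheses hold, since $\theta\in S$ and $D\geq a^{n-1}$. The elements $\sum_{i<n} x_i\theta^i$ with $x_i\in\bZ$ and $|x_i|\leq b\,a^{-i/n}/n$ show that $|S|\geq c(n)\,Y^{1/(8k)}$ with $c(n)>0$.
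\end{rmk}

\subsection{Two lemmas on subspaces of $K$}

Subspaces and dimensions are taken over $\bQ$. For subspaces $V,V'\subset K$, we denote by $VV'$ the span of the products $vv'$. The \emph{stabilizer} of a nonzero subspace $V$ is the subfield $\{x\in K:xV\subset V\}$. The theorem of Hou, Leung and Xiang \cite{HLX} states that, for nonzero $V$ and $V'$,
\begin{equation}\label{eq:kneser}
   \dim VV'\geq\dim V+\dim V'-\dim H,
\end{equation}
where $H$ is the stabilizer of $VV'$.

\begin{lemma}\label{lem:growth}
Let $W$ be a subspace which contains $1$ and generates the field $K$. If $j\geq1$ and $W^j\neq K$, then $\dim W^j\geq\frac{j+1}2\dim W$.
\end{lemma}

\begin{proof}
Let $H$ be the stabilizer of $W^j$, and put $V=HW$, so that $V^j=W^j$. For $1\leq i\leq j$, the stabilizer of $V^i$ contains $H$ and is contained in the stabilizer of $V^j$. Hence it equals $H$.

Since $W^j\neq K$, we have $H\neq K$, and so $W\not\subset H$. Thus $V$ is an $H$-vector space strictly containing $H$, and $\dim H\leq\frac12\dim V$. By \eqref{eq:kneser},
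\[
   \dim V^i\geq\dim V^{i-1}+\tfrac12\dim V\qquad(2\leq i\leq j).
\]
Adding these inequalities and using $\dim V\geq\dim W$ gives the result.
\end{proof}

\begin{lemma}\label{lem:pack}
If $S(\fa,b)$ spans a subspace of dimension $r$, then $|S(\fa,b)|\leq\big(1+2\,Y(\fa,b)^{1/n}\big)^r$.
\end{lemma}

\begin{proof}
Put $\eta=(\Nm\fa)^{-1/n}$. Distinct $x,y\in\fa^{-1}$ satisfy $|\Nm(x-y)|\geq(\Nm\fa)^{-1}$, so $\|x-y\|_\infty\geq\eta$. Work in the real span of $S(\fa,b)$, which has dimension $r$, with the norm $\|\cdot\|_\infty$. The open balls of radius $\eta/2$ around the points of $S(\fa,b)$ are disjoint, and they lie in the ball of radius $b+\eta/2$. Comparing volumes gives $|S(\fa,b)|\leq(1+2b/\eta)^r$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:cast}}

\begin{proof}
Take $c_2=\max\{c_1,3\}$. Since $Y\geq1$, we may assume that $|S|>c_1^n$.

For $j\geq1$, let $\Lambda_j$ be the module $\fa^{-j}$ with the norm $b^{-j}\|\cdot\|$. Then
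\[
   \covol(\Lambda_j)=D^{1/2}Y^{-j},
\]
and multiplication by any $s\in S$ is a contraction $\Lambda_j\to\Lambda_{j+1}$. The elements of $S$ have length at most $\sqrt n$ in $\Lambda_1$. By Proposition~\ref{prop:dense}, there is a nonzero $u\in\Lambda_1^\flat$. Applying Lemma~\ref{lem:funct} $k-1$ times, we get
\begin{equation}\label{eq:chain}
   s_1\cdots s_{k-1}\,u\in\Lambda_k^\flat\qquad\text{for all }s_1,\dots,s_{k-1}\in S.
\end{equation}

By hypothesis $\covol(\Lambda_k)>1$, so $\Lambda_k^\flat$ has rank less than $n$. Let $W$ be the span of $S$, and put $r=\dim W$. By \eqref{eq:chain}, $W^{k-1}u\neq K$, and hence $W^{k-1}\neq K$. As $1\in S$, Lemma~\ref{lem:growth} gives $kr/2<n$. Finally, by Lemma~\ref{lem:pack},
\[
   |S|\leq3^rY^{r/n}\leq3^nY^{2/k}.\qedhere
\]
\end{proof}

\begin{rmk}
Without \S\ref{sec:lattices}, one would apply Hadamard's inequality to $n$ independent products of elements of $S$. That argument needs the hypothesis $n^{n/2}Y^{k-1}<D^{1/2}$, which never holds when $\rho\leq n$. This is harmless in fixed degree, but it excludes even the cyclotomic fields of prime conductor.
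\end{rmk}

\section{Small primes in fields with many automorphisms}\label{sec:primes}

In this section we bound $M(X)$ from below. Let $m$ be the largest order of an abelian subgroup of $\Aut(K)$, and put
\begin{equation}\label{eq:Z}
   Z=D^{2/m}\,n^{n/m}\log D .
\end{equation}

\subsection{Abelian subgroups}

The following is a weak form of a theorem of Erd\H{o}s and Straus \cite{ES}.

\begin{lemma}\label{lem:abelian}
If $K$ is Galois over $\bQ$, then $m\gg\log n$.
\end{lemma}

\begin{proof}
A group of order $p^a$ has an abelian subgroup of order $p^b$ with $b(b+1)/2\geq a$ \cite[III.7.3]{Hu}. Apply this to the Sylow subgroups of $\Gal(K/\bQ)$. We obtain
\[
   \log n\leq\sum_{p\leq m}\frac{b_p(b_p+1)}2\log p,\qquad\text{with }p^{b_p}\leq m.
\]
For $p>\sqrt m$ we have $b_p\leq1$, so these primes contribute $O(m)$ by Chebyshev's bound. The remaining primes contribute $O(\sqrt m\log^2m)$.
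\end{proof}

\subsection{The count of primes}

Let $K/F$ be an abelian extension. Denote by $n_F$ and $D_F$ the degree and absolute discriminant of $F$. Let $\ff_\chi$ be the conductor of a character $\chi$ of $\Gal(K/F)$, and put
\[
   \cQ=\max_\chi\Nm\ff_\chi,\qquad\Delta=D_F\,\cQ\,n_F^{n_F}.
\]
We use the lower bound of Thorner and Zaman, which refines \cite{We}. Their exponents are explicit, but we only need the following form.

\begin{thm}[{\cite[\S3]{TZ}}]\label{thm:TZ}
If $\Delta\geq c_3$ and $X\geq\Delta^{c_3}$, then the number of primes of $F$ of norm at most $X$ which split completely in $K$ is at least
\[
   \frac{X}{[K:F]\,\Delta^{c_3}\log X}.
\]
\end{thm}

\begin{prop}\label{prop:primes}
If $\rho\geq c_4$ and $X\geq Z^{c_4}$, then $M(X)\geq X/(Z^{c_4}\log X)$.
\end{prop}

\begin{proof}
Let $F$ be the fixed field of an abelian subgroup of $\Aut(K)$ of order $m$. The conductor-discriminant formula reads $D=D_F^m\prod_\chi\Nm\ff_\chi$. It gives $D\leq(D_F\cQ)^m$.

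For a bound in the other direction, choose $\psi$ with $\Nm\ff_\psi=\cQ$. For every $\chi$, the ideal $\ff_\psi$ divides $\ff_\chi\ff_{\psi\chi^{-1}}$. Taking the product over $\chi$, we get $\cQ^m\leq\prod_\chi(\Nm\ff_\chi)^2$, and hence $(D_F\cQ)^m\leq D^2$. Since $n_F=n/m$, it follows that
\[
   \rho\leq D^{1/m}\leq\Delta\leq Z .
\]

Take $c_4\geq\max\{c_3,3\}$, so that Theorem~\ref{thm:TZ} applies. Each split prime of $F$ lies under $m$ primes of $K$ of the same norm. Hence $K$ has at least
\begin{equation}\label{eq:allprimes}
   X/(Z^{c_3}\log X)
\end{equation}
primes of norm at most $X$. Those not counted by $M(X)$ lie above a rational prime which is at most $\sqrt X$ or divides $D$. As $n\leq\log D\leq Z$, their number is at most
\[
   n(\sqrt X+2\log D)\leq3Z^2\sqrt X .
\]
If $c_4$ is large enough, this is at most half of \eqref{eq:allprimes}, and the proposition follows.
\end{proof}

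\section{Proof of the bound for the torsion}\label{sec:proof}

\subsection{The classes of $\ell$-th powers of small primes}

The next proposition holds for every number field $K\neq\bQ$. The pigeonhole argument over classes and units is that of \cite[Lemma~2.3]{EV}. Theorem~\ref{thm:cast} takes the place of the lower bound for the height of a generator used there.

\begin{prop}\label{prop:fiber}
Put $X=e^{-2n}D^{1/(8\ell^2)}$. Then
\[
   M(X)\leq c_5^n\,D^{1/(16\ell^2)}\cdot|\ell\,\Cl_K|\,\frac Rw .
\]
\end{prop}

\begin{proof}
We may assume that $M(X)>0$. For each prime $\fp$, the class of $\fp^\ell$ lies in $\ell\,\Cl_K$. So there are an ideal $\fc$ and a set $\cP$ of primes counted by $M(X)$ such that $|\cP|\geq M(X)/|\ell\,\Cl_K|$ and $\fp^\ell\fc^{-1}$ is principal for all $\fp\in\cP$.

Let $v$ run over the $s+1$ archimedean places of $K$. Let $|\cdot|_v$ be the usual absolute value on $K_v$, and put $n_v=[K_v:\bR]$. Let $\cH\subset\bR^{s+1}$ be the hyperplane $\sum_vy_v=0$, with the Lebesgue measure in any $s$ of the coordinates (of total mass $1$ if $s=0$). Define a homomorphism
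\[
   L:K^\times\longrightarrow\cH,\qquad L(\alpha)_v=n_v\Big(\log|\alpha|_v-\frac1n\log|\Nm\alpha|\Big).
\]
The lattice $L(\cO_K^\times)$ has covolume $R$, and the kernel of $L$ on $\cO_K^\times$ has order $w$.

Let $\Omega=\{y\in\cH:|y_v|\leq1\text{ for all }v\}$. We claim that $\vol(\Omega)\geq1$. This is clear if $s=0$. If $s\geq1$, then $2^{-s}\vol(\Omega)$ is the probability that a sum of $s$ independent uniform variables on $[-1,1]$ lies in $[-1,1]$. The density of the sum is even, supported in $[-s,s]$ and nonincreasing on $[0,s]$. Hence $\vol(\Omega)\geq2^s/s\geq1$.

For $z\in\cH$, let
\[
   T_z=\{\alpha\in K^\times:\ L(\alpha)\in z+\Omega\ \text{ and }\ (\alpha)=\fp^\ell\fc^{-1}\text{ for some }\fp\in\cP\}.
\]
This set is finite, and the average of $|T_z|$ over $z\in\cH/L(\cO_K^\times)$ is $w|\cP|\vol(\Omega)/R$. We can therefore fix $T=T_z$ with
\begin{equation}\label{eq:T}
   |T|\geq\frac{w\,M(X)}{R\,|\ell\,\Cl_K|}.
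\end{equation}

It remains to bound $|T|$ from above. Choose $\alpha_0\in T$ with $|\Nm\alpha_0|$ maximal, and let $\fp_0$ be its prime. Let $\alpha\in T$ have prime $\fp$, and put $\gamma=\alpha/\alpha_0$. Then $|\Nm\gamma|\leq1$ and $L(\gamma)_v\leq2$ for all $v$. Thus
\[
   (\gamma)=\fp^\ell\fp_0^{-\ell},\qquad\|\gamma\|_\infty\leq e^2 ,
\]
and so $\alpha_0^{-1}T\subset S(\fp_0^\ell,e^2)$. There are two cases.

\vspace{.5em}
\underline{Case 1}: every element of $T$ has prime $\fp_0$. Then $\alpha_0^{-1}T\subset S(\cO_K,e^2)$. By Lemma~\ref{lem:pack}, $|T|\leq(1+2e^2)^n\leq16^n$.

\vspace{.5em}
\underline{Case 2}: some $\alpha\in T$ has prime $\fp\neq\fp_0$. Then $\fp_0$ is the only prime at which $\gamma=\alpha/\alpha_0$ has negative valuation. Hence it is the only prime of $K$ above the prime $\fp_0\cap\bQ(\gamma)$ of $\bQ(\gamma)$. Its ramification index and residue degree are $1$, so $K=\bQ(\gamma)$. Thus $S(\fp_0^\ell,e^2)$ generates $K$. Moreover, since $\ell\geq2$,
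\[
   Y=Y(\fp_0^\ell,e^2)\leq e^{2n}X^\ell<D^{1/(8\ell)} .
\]
Theorem~\ref{thm:cast} applies with $k=4\ell$, and gives
\[
   |T|\leq c_2^n\,Y^{1/(2\ell)}\leq c_2^n\,D^{1/(16\ell^2)} .
\]

\vspace{.5em}
In both cases the proposition follows from \eqref{eq:T}, with $c_5=\max\{c_2,16\}$.
\end{proof}

\subsection{The main theorem}\label{sec:main}

We recall two estimates which are uniform in the degree. Louboutin \cite{Lo} proved that the residue of $\zeta_K$ at $1$ is at most $\big(\frac{e\log D}{2(n-1)}\big)^{n-1}$. By the class number formula, and since $e\log\rho>1$, this implies
\begin{equation}\label{eq:hR}
   |\Cl_K|\,\frac Rw\leq(e\log\rho)^nD^{1/2}.
\end{equation}
Friedman \cite{Fr} proved that
\begin{equation}\label{eq:Fr}
   R/w\geq0.09 .
\end{equation}
Together these give \eqref{eq:trivial}.

\begin{thm}\label{thm:main}
Let $K\neq\bQ$ be a number field and $\ell\geq2$ an integer. Let $m$ be the largest order of an abelian subgroup of $\Aut(K)$, and put
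\[
   \cE=\frac{\log D+n\log n}{m}+n\log\log3\rho .
\]
The following hold, with absolute implied constants.
\begin{enumerate}
\item We have
\[
   \log\Big(|\ell\,\Cl_K|\,\frac Rw\Big)\geq\frac{\log D}{16\ell^2}-O(\cE).
\]
\item We have
\[
   \log|\Cl_K[\ell]|\leq\Big(\frac12-\frac1{16\ell^2}\Big)\log D+O(\cE).
\]
\item If $K$ is Galois over $\bQ$, then \eqref{eq:main} holds. In particular, there is a constant $C(\ell)$ such that every Galois number field with $n\geq C(\ell)$ and $\rho\geq C(\ell)$ satisfies
\begin{equation}\label{eq:clean}
   |\Cl_K[\ell]|\leq D^{\frac12-\frac1{17\ell^2}} .
\end{equation}
\end{enumerate}
\end{thm}

\begin{proof}
(1) Since $\rho\geq\sqrt3$, we have $n\ll\cE$. Since $\log\log D=\log n+\log\log\rho$, the quantity $Z$ of \eqref{eq:Z} satisfies $\log Z\ll\cE$. Put $X=e^{-2n}D^{1/(8\ell^2)}$.

Suppose first that $\rho<c_4$ or $X<Z^{c_4}$. Then $\ell^{-2}\log D\ll n+\log Z\ll\cE$, and the claim follows from \eqref{eq:Fr}.

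Otherwise Proposition~\ref{prop:primes} applies. As $\log X\leq\log D\leq Z$, it gives
\[
   \log M(X)\geq\frac{\log D}{8\ell^2}-2n-(c_4+1)\log Z\geq\frac{\log D}{8\ell^2}-O(\cE).
\]
The claim now follows from Proposition~\ref{prop:fiber}.

\vspace{.5em}
(2) We have $|\Cl_K[\ell]|\cdot|\ell\,\Cl_K|=|\Cl_K|$. By \eqref{eq:hR},
\[
   \log|\Cl_K[\ell]|+\log\Big(|\ell\,\Cl_K|\,\frac Rw\Big)\leq\frac12\log D+O(\cE).
\]
Now apply (1).

\vspace{.5em}
(3) By Lemma~\ref{lem:abelian},
\[
   \cE\ll\frac{\log D}{\log n}+n\log\log3\rho=\Big(\frac1{\log n}+\frac{\log\log3\rho}{\log\rho}\Big)\log D .
\]
So \eqref{eq:main} follows from (2). The expression in parentheses tends to $0$ as $\min\{n,\rho\}\to\infty$, which gives \eqref{eq:clean}.
\end{proof}

\subsection{Some families of fields}

\begin{cor}
Fix $\ell\geq2$. The bound \eqref{eq:clean} holds for the following fields, where ``large'' means larger than a constant depending only on $\ell$:
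\begin{enumerate}
\item every Galois number field which contains an abelian field of large degree, and in particular every abelian field of large degree;
\item the division field $\bQ(E[N])$, for every elliptic curve $E$ over $\bQ$ and every large $N$;
\item the Hilbert class field of every imaginary quadratic field of large absolute discriminant;
\item all but finitely many Galois number fields of any given large degree.
\end{enumerate}
\end{cor}

\begin{proof}
In each case we check that $n$ and $\rho$ are large.

(1) An abelian field of degree $n'$ corresponds to $n'$ distinct primitive Dirichlet characters. At most $y^2$ primitive characters have conductor at most $y$. So at least half of the $n'$ characters have conductor greater than $(n'/2)^{1/2}$, and the root discriminant is at least $(n'/2)^{1/4}$. Neither the degree nor the root discriminant decreases in an extension.

(2) By the Weil pairing, $\bQ(E[N])$ contains the $N$-th cyclotomic field. So (1) applies.

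(3) Let $d$ be the discriminant of the quadratic field. The Hilbert class field is Galois over $\bQ$ and has root discriminant $|d|^{1/2}$. Its degree is twice the class number of $\bQ(\sqrt d)$, which tends to infinity with $|d|$ by Heilbronn's theorem.

(4) By Hermite's theorem, only finitely many fields of a given degree have $\rho<C(\ell)$.
\end{proof}

\begin{rmk}
When $n>9\ell+1$, the exponent in \eqref{eq:clean} is smaller than the exponent in \eqref{eq:EV}. Thus, for Galois fields of a fixed large degree, case (4) gives unconditionally a stronger bound than \cite{EV} obtains under GRH.
\end{rmk}

\end{document}
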